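\documentclass[a4paper,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=20mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,dsfont}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Qq}{\mathbb Q}
\newcommand{\Ee}{\mathbb E}
\newcommand{\Tt}{\mathbb T}
\newcommand{\I}{\mathds 1}
\newcommand{\dd}{\mathrm d}
\newcommand{\ee}{\mathrm e}
\newcommand{\Cl}{\mathcal C}
\newcommand{\Err}{\mathcal E}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Gg}{\mathscr G}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\allowdisplaybreaks

\title[Propagation of chaos for L\'evy driven Coulomb particles]{Propagation of chaos for L\'evy driven Langevin dynamics with the Coulomb potential}
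\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $N$ particles in $\R^3$ which repel each other through the exact Coulomb force in the mean-field scaling, and whose velocities are driven by independent $\alpha$-stable processes with $\alpha\in(1,2)$. We prove propagation of chaos towards the fractional Vlasov--Poisson--Fokker--Planck equation on every finite time interval, with polynomial rates, both pathwise and in total variation. The force is not regularised, the noise needs no Gaussian part, and the mean energy may be infinite. The proof combines Liouville's theorem on randomised backward clusters with a coupling which hides the force from outside a cluster in the small jumps of the noise.

\medskip
\noindent\textbf{Keywords:} Langevin dynamics; L\'evy noise; Coulomb potential; propagation of chaos; backward cluster

\smallskip
\noindent\textbf{MSC 2020:} 60K35, 60J76, 35Q83, 82C22
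\end{abstract}
\maketitle

\section{Introduction and Main Result}

A system of $N$ equal charges subject to friction, confinement and random forcing is described, in the mean-field scaling, by the Langevin dynamics
\begin{equation}\label{E1}
\begin{cases}
\dd X^i_t=V^i_t\,\dd t,\\
\dd V^i_t=\big(-\gamma V^i_t-\nabla U(X^i_t)+F^i_t\big)\,\dd t+\dd L^i_t,
\end{cases}
\qquad F^i_t:=\frac1N\sum_{j\ne i}K(X^i_t-X^j_t).
\end{equation}
Here $Z^i=(X^i,V^i)\in\R^3\times\R^3$ is the state of the $i$-th particle, $\gamma\ge0$ is the friction coefficient, $U$ is the external potential, and $K(x)=q\,x/|x|^3$ with $q>0$ is the Coulomb force. The $L^i$ are independent copies of a L\'evy process $L$. The initial states are independent of each other and of the noise, with common density $f_0$. For large $N$, each particle is expected to follow the McKean--Vlasov equation
\begin{equation}\label{E2}
\begin{cases}
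\dd \bar X_t=\bar V_t\,\dd t,\\
\dd \bar V_t=\big(-\gamma\bar V_t-\nabla U(\bar X_t)+E_t(\bar X_t)\big)\,\dd t+\dd L_t,
\end{cases}
\qquad E_t:=K*\rho_t,
\end{equation}
where $\rho_t$ is the density of $\bar X_t$. This property is called propagation of chaos \cite{Sz}. When $L$ is rotationally invariant and $\alpha$-stable, the law $f_t$ of $(\bar X_t,\bar V_t)$ solves the fractional Vlasov--Poisson--Fokker--Planck equation
$$
\partial_tf+v\cdot\nabla_xf+\operatorname{div}_v\big((E-\gamma v-\nabla U)f\big)=-(-\Delta_v)^{\alpha/2}f .
$$

For fixed $N$, Langevin dynamics with singular repulsion is exponentially ergodic under friction and confinement. This was proved in \cite{HM,LM} for Brownian noise, and by Bao, Fang and Wang \cite{BFW} for stable noise. The latter work, which is our starting point, covers \eqref{E1} with a harmonic trap. Its constants depend on $N$, so it does not describe a large system.

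The limit $N\to\infty$ is a long-standing problem for second order systems with Coulomb forces. Weaker singularities are treated in \cite{HJ,BDJ,NN}, and forces with an $N$-dependent cut-off in \cite{LP,HLP}. For the exact force and Brownian noise, Bresch, Jabin and Soler \cite{BJS} obtained the planar case for short times. Duerinckx and Jabin \cite{DJ} removed both the noise and the short-time restriction in the plane. In dimension three, the Brownian case was settled very recently, by Feng and Wang \cite{FW} for short times and by Jiang and Wu \cite{JW} on all finite intervals, while the noiseless case is open. For stable noise with $\alpha\in(1,2)$, the closest result we know is that of Hao, Jabir, Menozzi, R\"ockner and Zhang \cite{HJMRZ}. It concerns moderate interactions, in which the singular kernel is mollified at an $N$-dependent scale.

The tools used for Brownian noise are not available for jump noise. The weighted hierarchy estimates behind \cite{BJS,FW,JW} absorb a full velocity derivative into the dissipation, and they use Gaussian weights. A stable process dissipates only $\alpha/2$ derivatives and has no second moment. Nor can a force be removed by Girsanov's theorem, since changing the drift of a pure jump process produces a singular law on path space.

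Our main result is the mean-field limit of \eqref{E1} with the exact force. Let $\bar Z^i$ denote the solution to \eqref{E2} with initial state $Z^i_0$ and noise $L^i$. These processes are independent.

\begin{theorem}\label{thm1}
Let $L$ be a rotationally invariant $\alpha$-stable process with $\alpha\in(1,2)$. Let $U\in C^2(\R^3)$ have a bounded Hessian, and let $f_0$ be bounded with compact support. Then \eqref{E2} has a unique global solution for which $\rho$ is bounded on bounded time intervals. Moreover, for all $T,\varepsilon>0$ there are $c,C>0$ such that the following hold for all $N\ge2$.
\begin{itemize}
\item[{\rm(i)}] With probability at least $1-CN^{-c}$, no two particles come within distance $N^{-1-\varepsilon}$ during $[0,T]$, and there are $\vartheta_1,\dots,\vartheta_N\ge0$ with
$$
\sup_{t\le T}|Z^i_t-\bar Z^i_t|\le N^{-1/4+\varepsilon}+\vartheta_i\quad(1\le i\le N),\qquad \sum_{i=1}^N\vartheta_i^2\le N^\varepsilon .
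$$
\item[{\rm(ii)}] For every fixed $k\ge1$ and $t\in(0,T]$,
$$
\big\|{\rm Law}(Z^1_t,\dots,Z^k_t)-f_t^{\otimes k}\big\|_{\rm TV}\le C_{k,t}\,N^{-c}.
$$
\end{itemize}
\end{theorem}

We comment on the statement and on its proof.

\begin{remark}
\begin{itemize}
\item[{\rm(i)}] Only a lower bound on the small jumps and a moment of some positive order are used; see Theorem \ref{thm2}. The terms $\vartheta_i$ account for the few particles that are deflected in close encounters.

\item[{\rm(ii)}] The key step is a bound, uniform in $N$, on the joint density of a few particles on a good event (Proposition \ref{density}). We explore the past of these particles and collect those which came close to them. Inside this cluster the singular forces are kept, and Liouville's theorem bounds the density however violent the encounters are. The force from outside is the mean field plus a remainder. Each impulse of the remainder is cancelled by shifting two later jumps of the noise, chosen early enough that no close encounter can amplify the error in the meantime. Particles join the cluster at a Poisson rate proportional to the entropy cost of cancelling their force, so the cost of all remaining particles is automatically small.

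\item[{\rm(iii)}] Several ingredients have precedents. Backward clusters come from the derivation of the Boltzmann equation \cite{La,APST}. Changes of measure on finitely many particles appear in \cite{JTT}, and couplings by change of measure for kinetic equations in \cite{GW}. Conditioning a stable noise to make it Gaussian is in the spirit of \cite{Zh}. The weight $\sqrt{\log N}$ in Section \ref{sec6} is taken from \cite{LP}, and Section \ref{sec2} adapts \cite{LiP,Lo}.

\item[{\rm(iv)}] We do not cover $\alpha\le1$. The clusters are built at a length scale $\delta$ which must satisfy both $N\delta^2\ll1$ and $N\delta^{2/\alpha}\gg1$, and this forces $\alpha>1$. The constants depend on $T$, and we do not expect the exponent $1/4$ to be optimal.
\end{itemize}
\end{remark}

Section \ref{sec2} solves the limit equation. Section \ref{sec3} introduces the backward clusters and the good event. Section \ref{sec4} contains the coupling and the density estimate, which Section \ref{sec5} applies to close encounters. In Section \ref{sec6} we show that the good event persists, and prove Theorem \ref{thm1} in a more general form.

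\section{The Limit Equation}\label{sec2}

From now on $L$ is a L\'evy process in $\R^3$ with L\'evy measure $\nu$, and we assume the following.
\begin{itemize}\it
\item[$({\bf H}_0)$] $U\in C^2(\R^3)$ has a bounded Hessian, and $f_0$ is bounded with compact support.
\item[$({\bf H}_\nu)$] There are $\alpha\in(1,2)$ and $c_0,\theta\in(0,1]$ such that
$$
\nu(\dd z)\ge c_0|z|^{-3-\alpha}\I_{\{|z|\le c_0\}}\,\dd z,\qquad\int_{\{|z|>1\}}|z|^\theta\,\nu(\dd z)<\infty .
$$
\end{itemize}
The system \eqref{E1} has a unique global strong solution. Indeed, between the large jumps, It\^o's formula for $\big(1+\sum_i|Z^i|^2+\frac{2q}N\sum_{i<j}|X^i-X^j|^{-1}\big)^{1/2}$ excludes collisions and explosion, because the Coulomb terms cancel.

For $a>0$ let $K_a(x)=q\,x/(|x|\vee a)^3$. This is the average of $K$ over the ball of radius $a$ centred at $x$. We will use the elementary bounds
\begin{gather}
|K_a(x)-K_a(x')|\le C|x-x'|\big((|x|\vee a)^{-3}+(|x'|\vee a)^{-3}\big),\label{Klip}\\
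\big\||K|*g\big\|_\infty\le C\|g\|_\infty^{2/3}\|g\|_1^{1/3}.\label{Kint}
\end{gather}

\begin{proposition}\label{limit}
Equation \eqref{E2} has a unique solution such that $\sup_{t\le T}\|\rho_t\|_\infty<\infty$ for all $T$.
\end{proposition}

\begin{proof}
Replace $K$ by the Lipschitz kernel $K_a$, and denote the solution by $(X,V)$ and its field by $E$. We first bound its density on $[0,T]$ uniformly in $a$. Put $A_t=1+\int_0^t|E_s(X_s)|\,\dd s$ and $m(t)=(\Ee A_t^9)^{1/12}$. For $s\le t$, let $X_{s,t}$ be the position at time $t$ when $E$ is switched off at time $s$, and let $\rho_{s,t}$ be its density.

Given $L$, the flow has Jacobian $\ee^{-3\gamma t}$, so the state has a conditional density at most $C$. The state also lies within $CA_s$ of the field-free solution started at the origin. Splitting according to whether $A_s\le R$, we get $\rho_{s,t}\le CR^3+R^{-9}g$ for all $R>0$, where $\|g\|_1=m(s)^{12}$. Optimising in $R$ gives the first of the following bounds, and each implies the next:
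$$
\|\rho_{s,t}\|_4\le Cm(s)^3,\qquad\|E_s\|_\infty\le Cm(s)^3,\qquad\|\rho_{s,t}\|_\infty\le Cm(s)^9 .
$$
By H\"older's inequality, $(m^{12})'\le9m^{32/3}\|E_t\|_{12}\|\rho_{t,t}\|_4^{1/9}$, and hence $m'\le C\|E_t\|_{12}$.

Let $t_0\le s<t\le t_0+s_0$, with $s_0$ a small constant. The derivative of $X_{s,t}$ in $V_s$ is $(t-s)({\rm Id}+O(s_0))$, so $(X_s,X_{s,t})$ has a density at most $C(t-s)^{-3}$. For a test field $g$, put $\varphi(y)=\int g(x)\cdot K_a(x-y)\,\dd x$. The Calder\'on--Zygmund inequality gives $\|\nabla\varphi\|_{12/11}\le C\|g\|_{12/11}$. Differentiating $\varphi(X_{s,t})$ in $s$, and applying \eqref{Kint} conditionally on $X_{s,t}$, we find
\begin{align*}
\Big|\int g\cdot(E_t-K_a*\rho_{t_0,t})\Big|&\le C\int_{t_0}^t(t-s)\,\Ee\big[|\nabla\varphi(X_{s,t})|\,|E_s(X_s)|\big]\,\dd s\\
&\le C\int_{t_0}^t(t-s)\min\{(t-s)^{-2},m(t)^9\}\int|\nabla\varphi|\,\rho_{s,t}^{1/3}\,\dd y\,\dd s .
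\end{align*}
Since $\|\rho_{s,t}^{1/3}\|_{12}\le Cm(t)$, it follows that $m'\le Cm(t_0)^3+Cm\log(2+m)$ on $[t_0,t_0+s_0]$. By iteration, $m$ and $\|\rho_{t,t}\|_\infty$ are bounded on $[0,T]$ uniformly in $a$.

Now take two solutions $Z,Z'$ with bounded spatial densities, the same data, and kernels $K_a,K_{a'}$, where $a,a'\ge0$ and $K_0=K$. With the concave function $\varpi(r)=r\log(\ee+1/r)$, any bounded probability density $\rho$ satisfies $\int|K_a(x-y)-K_a(x-y')|\rho(x)\,\dd x\le C\varpi(|y-y'|)$. Thus $Q(t)=\Ee\sup_{s\le t}|Z_s-Z'_s|$ satisfies $Q(t)\le C\int_0^t(\varpi(Q)+a+a')\,\dd s$. Osgood's lemma gives convergence as $a\to0$, as well as uniqueness.
\end{proof}

\section{Backward Clusters and the Good Event}\label{sec3}

\subsection{Parameters and decomposition of the noise}
Fix $T$, and fix $\sigma\in(0,1/100]$ so small that $\alpha_0:=(1-4\sigma)^{-1}\le\alpha$. Put $\beta=2/\alpha_0-1=1-8\sigma$ and
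$$
D=N^\kappa,\quad\delta=N^{-1/2-\sigma},\quad r_0=N^{-1}D^{-8},\quad r_1=N^{-1/3}D,\quad\Delta=\delta^{\beta/2}N^{-\sigma/2}=N^{-1/4+\sigma+4\sigma^2}.
$$
We write $a\prec b$ if $a\le D^{C_0}b$ for a numerical constant $C_0$. Finitely many such constants occur, and $\kappa>0$ is chosen so that $D^{C_0}\le N^{\sigma/100}$ for all of them, including the explicit exponents of $D$ below. Constants $c,C$ may depend on everything except $N$, which is taken large. In particular constants, powers of $\log N$ and $\ee^{C\sqrt{\log N}}$ are at most $D$. A quantity is \emph{negligible} if it is $O(\exp(-N^c))$. An event is \emph{likely} if its probability is at least $1-CN^{-c}$.

We split the force at distance $r_1$. Set
$$
K^\flat=K_{r_0}-K_{r_1},\qquad\bar E_t=K_{r_1}*\rho_t,\qquad\Err(t)=\sup_x\Big|\frac1N\sum_jK_{r_1}(x-X^j_t)-\bar E_t(x)\Big|.
$$
By Proposition \ref{limit}, $|\bar E|\le C$, $|\nabla\bar E|\le C\log N$ and $|\bar E-E|\le Cr_1$.

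Let $\Hh=\{2^{-l}\delta:l\ge0,\ 2^{-l}\delta>r_0/2\}$, with smallest element $h_*\in(r_0/2,r_0]$. For $h\in\Hh$, let $\mathcal N_h$ be the centred Gaussian law with covariance $\ell_h^2\,{\rm Id}$, where $\ell_h=(h/D^6)^{1/\alpha_0}$. For a small constant $c_1$, the measure $\nu_N=c_1\sum_h\ell_h^{-\alpha_0}\mathcal N_h$ has density at most $c_0|z|^{-3-\alpha_0}$. It is therefore dominated by $\nu$ on $\{|z|\le c_0\}$, and its mass outside this ball is negligible. We thin the jumps of $L^j$, and change the noises on an event of negligible probability, keeping $E$ fixed. In this way we may assume that, on $[0,T+1]$,
$$
L^j=\Lambda^j+M^j,
$$
where $M^j$ is a compound Poisson process with L\'evy measure $\nu_N$, independent of $\Lambda^j$. Thus $M^j$ has jumps of \emph{level} $h$ at rate $c_1D^6/h$, with sizes of law $\mathcal N_h$.

Let $\Gg$ be generated by all the $\Lambda^j$ and by the times and levels of the jumps of all the $M^j$. We write $\Pp^\Gg$ and $\Ee^\Gg$ for conditioning on $\Gg$. Put
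$$
\Theta_j=\sup_{t\le T+1}|\Lambda^j_t|+\sum_{t\le T+1}|\Lambda^j_t-\Lambda^j_{t-}|\,\I_{\{|\Lambda^j_t-\Lambda^j_{t-}|>1\}},
$$
and call $j$ \emph{fast} if $\Theta_j>D^{1/2}$.

\begin{lemma}\label{noise}
It is likely that the following hold on $[0,T+1]$ for all $j$.
\begin{itemize}
\item[{\rm(a)}] For $h\in\Hh$, every open interval of length $h/(3D^5)$ contains a jump of $M^j$ of level $h$.
\item[{\rm(b)}] There is a partition into at most $\log^2N$ intervals on which $\Lambda^j$ oscillates by at most $3$.
\item[{\rm(c)}] $\Theta_j\le N^{2/\theta}$, and at most $ND^{-\theta/4}$ indices are fast.
\item[{\rm(d)}] $\sup|M^j|\le N^{-1/5}$.
\item[{\rm(e)}] For dyadic $w\in[1/N,1]$, there is a partition into at most $w^{-2}\log^2N$ intervals on which $L^j$ oscillates by at most $2w$.
\end{itemize}
\end{lemma}

\begin{proof}
Property (a) is a Poisson estimate, and (c) follows from $\Ee\Theta_j^\theta\le C$. The variance rate of $M^j$ is at most $C\delta^\beta\le N^{-0.46}$, and $\ell_h\le N^{-0.46}$, so the exponential maximal inequality gives (d). We have $\Pp(\sup_{s\le cw^2}|L_s|>w)\le1/2$ for $w\le1$. Successive exit times from balls of radius $w$ then give (e). Finally, (d) and (e) imply (b).
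\end{proof}

We always work on the event (a)--(c), which belongs to $\Gg$. Define the \emph{free motion} $z^j=(x^j,v^j)$, which is $\Gg$-measurable, by
$$
\dd x^j=v^j\,\dd t,\qquad\dd v^j=-(\gamma v^j+\nabla U(x^j))\,\dd t+\dd\Lambda^j,\qquad z^j_0=0 .
$$
For $j\ne k$ put $r_{jk}=|X^j-X^k|$, $y_{jk}=x^j-x^k$ and $Y_{jk}=X^j-X^k-y_{jk}$. For $0<h\le\delta$ define the tubes
$$
\mathcal T^{h,n}_{jk}=\Big\{y\in\R^3:\ |y|\le2D+1,\ \min_{nh\le u\le(n+2)h}|y+y_{jk}(u)|\le9Dh\Big\}.
$$
The next lemma shows that large velocities do not increase the number of encounters of a pair.

\begin{lemma}\label{tube}
The set $\{t\le T+1:|y_{jk}(t)|\le3D\}$ is covered by at most $C\log^2N$ intervals. On each of them, either $|y_{jk}'|\le21D$, or $y_{jk}'\cdot e\ge\max\{|y_{jk}'|/2,10D\}$ for a fixed unit vector $e$. Moreover,
\begin{equation}\label{tubevol}
\sum_{0\le n\le T/h}|\mathcal T^{h,n}_{jk}|\le CD^4h^2 .
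\end{equation}
\end{lemma}

\begin{proof}
Refine the partitions in (b) for $j$ and $k$ into intervals whose length is at most a small constant. Suppose that $|y_{jk}(t_0)|\le3D$ at some point of such an interval, and let $w_0=y_{jk}'(t_0)$. Gronwall's lemma gives $|y_{jk}'-w_0|\le|w_0|/4+D$ on the interval. The two cases are $|w_0|\le16D$ and $|w_0|>16D$.

It follows that $\int|y_{jk}'|\I_{\{|y_{jk}|\le3D\}}\,\dd t\le D^2$. Let $l_n$ be the part of this integral over $[nh,(n+2)h]$. Then $\mathcal T^{h,n}_{jk}$ is covered by $1+l_n/(Dh)$ balls of radius $10Dh$. Summing over $n$ gives \eqref{tubevol}.
\end{proof}

\subsection{Contacts, marks and clusters}
Let
$$
d_{jk}(s,h)=\min_{s\le u\le s+h}|Y_{jk}(s)+y_{jk}(u)| .
$$
Given $\Gg$, this is a prediction, made at time $s$, of the closest approach during $[s,s+h]$. We say that $j$ and $k$ are \emph{in contact} throughout the \emph{slot} $(n\delta,(n+1)\delta]$ if $d_{jk}(n\delta,2\delta)\le5D\delta$.

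For $p\in\{3,4,5\}$, let $h^{(p)}_{jk}(s)$ be the largest $h\in\Hh$ with $d_{jk}(s,h)\ge pDh$, or $h_*$ if there is none. If this inequality holds for $h$, it holds for all smaller values. The \emph{safe time} of particle $j$ is
$$
h_j(s)=\delta\wedge\min\big\{h^{(3)}_{jk}(s):k\text{ is in contact with }j\text{ at time }s\big\}.
$$
Conditionally on $\Gg$ and on all trajectories, we attach to each ordered pair $(j,k)$ an independent Poisson process of \emph{marks}, with intensity
\begin{equation}\label{rate}
c_{jk}(s)=N^{\sigma-2}\,r_{jk}(s)^{-4}\,\I_{\{\delta\le r_{jk}(s)\le r_1\}}\,h_j(s)^{-\beta}.
\end{equation}
The marks do not affect the dynamics. There is an \emph{arrow} $j\to k$ at time $s$ if $(j,k)$ has a mark at $s$, or if $j$ and $k$ are in contact at $s$.

Given a set $S$ of \emph{roots} with times $t_i\in[0,T]$, $i\in S$, we run time backwards and apply the following rules.
\begin{itemize}
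\item The root $i$ becomes active at time $t_i$, unless it is already active.
\item If an arrow at the current time leads from an active particle to an inactive one, the latter becomes active. This rule is repeated at the same instant as long as it applies.
\item An active particle stays active down to time $0$.
\end{itemize}
The \emph{backward cluster} $A$ is the set of activated particles. Let $\tau_j$ be the activation time of $j\in A$, and put $A(s)=\{j\in A:\tau_j\ge s\}$. The roots are \emph{separated} if $\tau_i=t_i$ for all $i\in S$. This is automatic when all $t_i$ are equal.

For a single root $(j,t)$, we denote the cluster by $\Cl(j,t)$ and put
$$
\Gamma(j,t)=\int_0^t\sum_{i\in A(s),\,k\notin A(s)}c_{ik}(s)\,\dd s .
$$
The set $\Cl(j,t)$ increases with $t$. For several roots, $A(s)$ is the union of the active sets of the single roots.

\subsection{The good event}
Let $\Tt\subset[0,T]$ be a grid with mesh at most $N^{-20/\theta}$ and at most $CN^{20/\theta}$ points, which contains $T$ and all multiples of $\delta$ in $[0,T]$. Put $n_1=\lceil2(20/\theta+4)/\sigma\rceil$ and $n_0=2n_1^2$. The impulses exchanged at short range are measured by
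$$
J_{jk}(B)=\frac1N\int_Br_{jk}^{-2}\,\I_{\{r_{jk}\le r_1\}}\,\dd s,\qquad J_{jk}(t)=J_{jk}([0,t]),\qquad I_j(t)=\sum_{k\ne j}J_{jk}(t).
$$
Let $G_t$ be the event that, for all $s\le t$ and all $j\ne k$,
\begin{itemize}
\item[(G1)] $|Z^j_s-z^j_s|\le D$ and $r_{jk}(s)\ge r_0$;
\item[(G2)] every ball of radius $r_1$ contains at most $D^4$ particles at time $s$;
\item[(G3)] $J_{jk}(s)\le D^{13}$;
\item[(G4)] $\Err(s)\le\Delta N^{\sigma/4}$;
\item[(G5)] $|\Cl(j,s)|\le n_0$.
\end{itemize}
Only (G5) involves the marks. Under (G1) we have $|Y_{jk}|\le2D$ and $|Y_{jk}'|\le2D$. Under (G1) and (G4),
\begin{equation}\label{force}
\int_0^s|F^j_u|\,\dd u\le C+qI_j(s).
\end{equation}

\begin{lemma}\label{safe}
\begin{itemize}
\item[{\rm(i)}] Suppose that {\rm(G1)} holds on $[0,t]$. Then particles which are not in contact are at distance at least $\delta$. Moreover, $r_{jk}(u)\ge h_j(s)$ for all $k\ne j$ and $s\le u\le(s+h_j(s))\wedge t$.
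\item[{\rm(ii)}] If {\rm(G1)} and {\rm(G3)} hold on $[0,t]$, then $\int_0^th^{(5)}_{jk}(s)^{-\beta}\,\dd s\prec\delta^{-\beta}$ for all $j\neq k$.
\item[{\rm(iii)}] $\Pp^\Gg(G_t,\ \Gamma(j,t)>D)$ is negligible, uniformly in $j$ and $t$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) If $j,k$ are not in contact in the $n$-th slot, then $r_{jk}\ge5D\delta-4D\delta$ on $[n\delta,(n+2)\delta\wedge t]$. If they are in contact and $h=h_j(s)>h_*$, then $r_{jk}(u)\ge3Dh-2Dh$. If $h=h_*$, use $h_*\le r_0$.

(ii) Let $\mu(h)$ be the measure of $\{s\le t:d_{jk}(s,h)<5Dh\}$. Each such $s\le t-h$ is within $h$ of a time $u\le t$ with $r_{jk}(u)\le7Dh$. This $u$ belongs to one of the intervals of Lemma \ref{tube}, which we intersect with $[0,t]$. We count the cells $[lh,(l+1)h]$ containing such a $u$.

On an interval of the second kind, $(X^j-X^k)\cdot e$ increases at rate at least $8D$, so there are at most three cells. On an interval of the first kind, every such cell contained in the interval has $r_{jk}\le30Dh$ throughout. It thus contributes at least $(900D^2Nh)^{-1}$ to $J_{jk}(t)$. By (G3), $\mu(h)\prec h+Nh^2$. Since $N\delta^2\le1$, the integral is at most
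$$
T\delta^{-\beta}+\sum_{h\in\Hh,\,h<\delta}h^{-\beta}\mu(2h)\prec\delta^{-\beta}.
$$

(iii) Condition on the trajectories. In backward time, the marks from an active to an inactive particle form a counting process whose total compensator is $\Gamma(j,t)$. Each of these marks enlarges the cluster. By a time change, the probability in question is at most the probability that a Poisson variable of mean $D$ does not exceed $n_0$.
\end{proof}

\section{Coupling and Density Estimate}\label{sec4}

\subsection{Hiding a force in the small jumps}
A \emph{schedule} is a deterministic set $A$ of at most $\log^3N$ indices, together with deterministic times $\tau_j\in[0,T]$, $j\in A$. Define $A(s)$ as above, and let $t=\max\tau_j$. Given processes $\widetilde M^j$, the \emph{reference system} is defined for $j\in A$ and $s\le\tau_j$ by $\widetilde Z^j_0=Z^j_0$, $\dd\widetilde X^j=\widetilde V^j\,\dd s$ and
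\begin{equation}\label{ref}
\dd\widetilde V^j=\Big(-\gamma\widetilde V^j-\nabla U(\widetilde X^j)+\bar E_s(\widetilde X^j)+\frac1N\sum_{k\in A(s)}K^\flat(\widetilde X^j-\widetilde X^k)\Big)\dd s+\dd\Lambda^j+\dd\widetilde M^j .
\end{equation}
The force omitted from \eqref{ref}, and the norm in which we measure it, are
$$
R^j_s=F^j_s-\bar E_s(X^j_s)-\frac1N\sum_{k\in A(s)}K^\flat(X^j_s-X^k_s),\qquad\|R\|_u^2=\sum_{j\in A}\int_0^{u\wedge\tau_j}|R^j_s|^2\,h_j(s)^{-\beta}\,\dd s .
$$

\begin{proposition}\label{coupling}
For every schedule, there are processes $\widetilde M^j$ and a probability $\Qq\ll\Pp^\Gg$ with the following properties.
\begin{itemize}
\item[{\rm(i)}] Under $\Qq$, the family $(Z^j_0,\widetilde M^j)_{j\in A}$ has the law of $(Z^j_0,M^j)_{j\in A}$ under $\Pp^\Gg$. Moreover, $\Pp^\Gg(\dd\Qq/\dd\Pp^\Gg<\ee^{-1})\le\exp(-N^{\sigma/4}/8)$.
\item[{\rm(ii)}] If {\rm(G1)} holds on $[0,t]$ and $\|R\|_t^2<N^{-\sigma/3}$, then
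\begin{equation}\label{close}
|X^j_s-\widetilde X^j_s|\le r_0/10,\qquad|V^j_s-\widetilde V^j_s|\le N^{-2/5}\qquad(j\in A,\ s\le\tau_j).
\end{equation}
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: construction.} Let $\varsigma$ be the infimum of the times $u\le t$ at which (G1) fails or $\|R\|_u^2\ge N^{-\sigma/3}$, with $\varsigma=t$ if there are none. For $s<\varsigma\wedge\tau_j$, let $g^j_s$ be the drift of $V^j$ minus the drift of $\widetilde V^j$. Put $g^j_s=0$ afterwards.

Write $h=h_j(s)$ and $h'=h/D^5$. Let $a$ and $b$ be the first jump times of $M^j$ of level $h$ after $s$ and after $s+2h'/3$, respectively. By Lemma \ref{noise}(a), $a-s\le h'/3\le b-a$ and $b\le s+h'$. We obtain $\widetilde M^j$ from $M^j$ by adding
$$
\frac{b-s}{b-a}\,g^j_s\,\dd s\ \text{ to the jump at }a,\qquad-\frac{a-s}{b-a}\,g^j_s\,\dd s\ \text{ to the jump at }b,
$$
and integrating over $s$. The shift of a jump depends only on the strict past. Hence $\widetilde M$ and $\widetilde Z$ are defined recursively over the finitely many jump times.

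These two shifts cancel the effect of the impulse $g^j_s\,\dd s$ on both position and velocity from time $b$ on. Consequently $(\xi^j,\eta^j)=Z^j-\widetilde Z^j$ satisfies, for $u\le\varsigma\wedge\tau_j$,
\begin{equation}\label{xieta}
|\eta^j_u|\le\int\I_{\{s\le u\le s+h_j'(s)\}}|g^j_s|\,\dd s,\qquad|\xi^j_u|\le\int\I_{\{s\le u\le s+h_j'(s)\}}\,h_j'(s)\,|g^j_s|\,\dd s .
\end{equation}

\emph{Step 2: stability.} As long as $|\xi^k|\le r_0/4$ for all active $k$, we have
$$
|g^j_u-R^j_u|\le C\Big(|\eta^j_u|+|\xi^j_u|\log N+\sum_{k\in A(u)\setminus\{j\}}\frac{|\xi^j_u|+|\xi^k_u|}{Nr_{jk}(u)^3}\Big).
$$
Insert \eqref{xieta}. By Lemma \ref{safe}(i), $r_{jk}(u)$ is at least $h_j(s)$ in the integral for $\xi^j_u$, and at least $h_k(s)$ in the integral for $\xi^k_u$. We apply Young's inequality at each level, and bound the weight at time $u$ by $h_*^{-\beta}$. This gives
\begin{align*}
\|g-R\|_u&\le C|A|^2h_*^{-\beta/2}\sum_{h\in\Hh}\Big(1+\frac{h'}{Nh^3}\Big)h'h^{\beta/2}\,\|g\|_u\\
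&\le C|A|^2\Big(\delta\Big(\frac\delta{h_*}\Big)^{1/2}+\frac{D^{-10}}{Nh_*}\Big)\|g\|_u\le\frac12\|g\|_u .
\end{align*}
So $\|g\|_u\le2N^{-\sigma/6}$. By \eqref{xieta} and the Cauchy--Schwarz inequality,
$$
|\eta^j_u|\le\delta^{(1+\beta)/2}\|g\|_u\le N^{-2/5},\qquad|\xi^j_u|\le\delta^{(3+\beta)/2}\|g\|_u\le2N^{-1+4\sigma^2-\sigma/6}\le r_0/10 .
$$
By continuity of $\xi$, these estimates hold up to time $\varsigma$. This proves (ii).

\emph{Step 3: change of measure.} A jump of level $h$ is shifted by at most $2\int|g^j_s|\,\dd s$, where the integral is over a set of times of measure at most $h$. Each $s$ contributes to two jumps, and $h/\ell_h^2\le D^{12}h^{-\beta}$. Therefore, on every path,
$$
\sum_{\rm jumps}\frac{|{\rm shift}|^2}{\ell_h^2}\le8D^{12}\|g\|_\varsigma^2\le N^{-\sigma/4}.
$$
Given $\Gg$, the jump sizes are independent Gaussian vectors and the shifts are predictable. The discrete Girsanov formula provides $\Qq$. Its density is $\exp(\mathfrak m-\langle\mathfrak m\rangle/2)$, where $\mathfrak m$ is a martingale with conditionally Gaussian increments and $\langle\mathfrak m\rangle\le N^{-\sigma/4}$. The exponential martingale inequality completes the proof of (i).
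\end{proof}

\subsection{The density estimate}
For $W\ge0$ on $(\R^6)^S$, let $W^+$ be the supremum of $W$ over all perturbations of each position by at most $r_0/10$ and of each velocity by at most $N^{-2/5}$.

\begin{proposition}\label{density}
Let $S$ be a set of $k\le\log^2N$ roots with times $t_i$, let $t=\max t_i$, and let $A$ be their backward cluster. Let $0\le W\le N^{10k}$, where $W$ may depend on $\Gg$. Then, for $n\ge0$,
$$
\Ee^\Gg\Big[W\big((Z^i_{t_i})_{i\in S}\big);\ G_t,\ \text{the roots are separated},\ |A|\ge k+n\Big]\le C^kN^{-n\sigma/2}\int W^++\exp(-N^c).
$$
\end{proposition}

\begin{proof}
\emph{Step 1: expansion over clusters.} On $G_t$ we have $|A|\le n_0k$. By Lemma \ref{safe}(iii), we may assume that $\Gamma(i,t_i)\le D$ for all roots. The pair $(A,\tau)$ is then \emph{admissible}, which means that:
\begin{itemize}
\item (G1)--(G4) hold on $[0,t]$;
\item every particle in contact with a member of $A(s)$ at time $s$ belongs to $A(s)$;
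\item $\int_0^t\sum_{i\in A(s),\,m\notin A(s)}c_{im}(s)\,\dd s\le kD$.
\end{itemize}
For a deterministic schedule, admissibility does not involve the marks.

List $A\setminus S$ as $m_1,\dots,m_p$ in order of activation, and write $s_l=\tau_{m_l}$, so that $s_1\ge\dots\ge s_p$. Each $m_l$ is activated by a parent $i_l\in S\cup\{m_1,\dots,m_{l-1}\}$. Almost surely, this happens in one of three ways:
\begin{itemize}
\item[(a)] $s_l$ is a mark of $(i_l,m_l)$, with $s_l<\tau_{i_l}$ and $s_l\notin\delta\mathbb N$;
\item[(b)] the two particles are in contact at $s_l$, and $s_l\in\delta\mathbb N$;
\item[(c)] the two particles are in contact at $s_l$, and $s_l=\tau_{i_l}$.
\end{itemize}
Let $\chi_l=c_{i_lm_l}(s_l)$ in case (a), and let $\chi_l$ be the indicator of the contact otherwise. By Campbell's formula, the expectation is at most a negligible term plus
\begin{equation}\label{expansion}
\sum_{n\le p\le n_0k}\ \sum_{\text{labels, parents, types}}\int\Ee^\Gg\Big[W\prod_{l=1}^p\chi_l;\ (A,\tau)\text{ is admissible}\Big]\,\dd s_p\cdots\dd s_1 .
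\end{equation}
According to the type, $\dd s_l$ is Lebesgue measure, counting measure on $\delta\mathbb N$, or the unit mass at $\tau_{i_l}$. The times obey the ordering above and $s_l\le\tau_{i_l}$. The schedule in each integrand is deterministic.

\emph{Step 2: passage to the reference system.} On the admissible event, (G2), (G4) and Lemma \ref{safe}(i) give, for $j\in A(s)$,
$$
|R^j_s|^2h_j^{-\beta}\le2\Delta^2N^{\sigma/2}h_j^{-\beta}+2q^2D^4N^{-\sigma}\sum_{m\notin A(s)}c_{jm}(s).
$$
All contact partners of $j$ are active, and $h^{(3)}\ge h^{(5)}$. Lemma \ref{safe}(ii) therefore yields
$$
\|R\|_t^2\prec\Delta^2N^{\sigma/2}\delta^{-\beta}+N^{-\sigma}\prec N^{-\sigma/2}.
$$
Hence \eqref{close} holds for the coupling of Proposition \ref{coupling}.

Put $\zeta_j=\widetilde Z^j_{\tau_j}$. Given the noise, the variables $\zeta_j$ determine the reference paths, by solving \eqref{ref} backwards. Let $\widetilde Z^{(l)}$ be the backward solution for the smaller schedule $S\cup\{m_1,\dots,m_{l-1}\}$, with the same $\zeta_j$. It does not depend on $(s_{l'},\zeta_{m_{l'}})$ for $l'\ge l$, and it agrees with $\widetilde Z$ at all times $s\ge s_l$. Let $\widetilde h_l(s)$ be the minimum of $\delta$ and of the $h^{(4)}$ of its active pairs, computed from its positions.

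Write $\zeta_{m_l}=(x,v)$, and let $x'$ be the position of $i_l$ in $\widetilde Z^{(l)}$ at time $s_l$. By \eqref{close}, we have $W\le W^+((\zeta_i)_{i\in S})$ and $|v-v^{m_l}_{s_l}|\le D+1$. In cases (b) and (c),
$$
\chi_l\le\I\big\{x'-x-y_{i_lm_l}(s_l)\in\mathcal T^{\delta,n_l}_{i_lm_l}\big\},
$$
where $n_l$ is the index of the slot of $s_l$. In case (a), the contact partners of $i_l$ at time $s_l$ are active slightly after $s_l$, so they belong to the smaller schedule. Thus $\widetilde h_l(s_l)\le h_{i_l}(s_l)$ by \eqref{close}. Likewise, for $s>s_l$, $\widetilde h_l(s)$ is at least the smallest true $h^{(5)}$ of an active pair. By Lemma \ref{safe}(ii), there is a deterministic $H\prec\delta^{-\beta}$ such that
$$
\chi_l\le CN^{\sigma-2}|x'-x|^{-4}\,\I_{\{|x'-x|\ge\delta/2\}}\ \widetilde h_l(s_l)^{-\beta}\ \I\Big\{\int_{s_l}^t\widetilde h_l^{-\beta}\,\dd s\le H\Big\}.
$$
We have bounded the integrand in \eqref{expansion} by a functional of the reference system alone. By Proposition \ref{coupling}(i), we may replace $\Ee^\Gg$ by $\ee$ times the expectation under $\Qq$. The total error is negligible, since the functionals and the total mass of the sums are at most $\exp(C\log^4N)$.

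\emph{Step 3: Liouville's theorem.} Under $\Qq$, the noise is independent of the initial states, and its law does not depend on the times $\tau_j$. Fix the noise. The map $(Z^j_0)_{j\in A}\mapsto(\zeta_j)_{j\in A}$ is the flow of \eqref{ref}, with the $j$-th state frozen after $\tau_j$. It is a bi-Lipschitz bijection with Jacobian $\exp(-3\gamma\sum\tau_j)$. Hence $(\zeta_j)_{j\in A}$ has a density at most $C^{k+p}$.

We now integrate over $(s_l,\zeta_{m_l})$ for $l=p,p-1,\dots,1$, in this order. In cases (b) and (c), the result is $\prec\delta^2$ by \eqref{tubevol}. In case (a), integration over $\zeta_{m_l}$ gives a factor $CD^3N^{\sigma-2}\delta^{-1}$, and
$$
\int_0^t\widetilde h_l(s)^{-\beta}\,\I\Big\{\int_s^t\widetilde h_l^{-\beta}\le H\Big\}\,\dd s\le H .
$$
These bounds are uniform in the remaining variables. There are at most $N$ labels, $(n_0+1)k$ parents and three types. So each added particle contributes a factor
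$$
\prec N\delta^2+N^{\sigma-1}\delta^{-1-\beta}\le2N^{-\sigma}.
$$
It remains to integrate over the roots and to sum over $p\ge n$.
\end{proof}

\section{Close Encounters}\label{sec5}

By \eqref{force}, Lemma \ref{noise}(d) and Gronwall's lemma, there is a constant $C_1$ such that, on $G_s$, the bound $I_j(s)\le2n_0+1$ implies $|Z^j_s-z^j_s|\le C_1$. We call $j$ \emph{calm} at time $s$ if the latter inequality holds. Define
$$
\psi(x,v)=\frac{\I_{\{r_0\le|x|\le r_1\}}}{N^2|x|^3\big((|v|\vee N^{-1/3})\wedge1\big)^3},\qquad S_{jk}(B)=\int_B\I_{G_s}\,\psi(Z^j_s-Z^k_s)\,\dd s .
$$
Let $B'_{jk}$ be the set of times in $[0,T]$ at which $\Cl(j,s)\cup\Cl(k,s)\ne\{j,k\}$. Let $B''_{jk}$ be the set of times at which both particles are calm.

\begin{lemma}\label{stats}
It is likely that the following hold, where $t$ ranges over the points of $\Tt$ for which $G_t$ occurs.
\begin{itemize}
\item[{\rm(i)}] $\Gamma(j,t)\le D$ and $|\Cl(j,t)|\le n_1$ for all $j$. If a slot starts at $t$, the connected components of its contact graph have size at most $n_1$. Each grid cell contains at most one mark.
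\item[{\rm(ii)}] Every ball of radius $2r_1$ contains at most $CNr_1^3$ calm particles at time $t$.
\item[{\rm(iii)}] $r_{jk}(t)\ge2r_0$ and $r_{jk}(0)\ge1/N$ for all $j\ne k$.
\item[{\rm(iv)}] With sums over all pairs, unless indicated otherwise,
\begin{gather*}
\sum S_{jk}([0,T])\le D^{11},\qquad\sum S_{jk}(B'_{jk})\le N^{-\sigma/3},\\
\sum S_{jk}(B''_{jk})\le D^{1/2},\qquad\sum_{j\ {\rm fast}}\sum_kS_{jk}(B''_{jk})\le D^{-\theta/8}.
\end{gather*}
\item[{\rm(v)}] For all $s\in\Tt$, every ball of radius $r_1$ contains at most $CNr_1^3$ of the points $\bar X^j_s$, and $\sup_x|N^{-1}\sum_jK_{r_1}(x-\bar X^j_s)-\bar E_s(x)|\le Cr_1$.
\end{itemize}
\end{lemma}

\begin{proof}
When applying Proposition \ref{density}, we may restrict each root to the ball of radius $D$ around its free state.

(i) The bound on $\Gamma$ is Lemma \ref{safe}(iii). With one root, $\Pp^\Gg(G_t,|\Cl(j,t)|>n_1)\le CD^6N^{-n_1\sigma/2}$. A contact component of size larger than $n_1$ contains a tree with $n_1+1$ vertices. Take these as roots at the start of the slot. By \eqref{tubevol}, the probability that such a tree exists is at most $CND^6(CND^7\delta^2)^{n_1}$. Both bounds can be summed over $j$ and $\Tt$, by the choice of $n_1$. The total intensity of the marks is at most $N^4$, which gives the last assertion.

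(ii) Take $k=\lceil\log N\rceil$ roots, all calm and in a fixed ball of radius $3r_1$. The $k$-th factorial moment of the number of calm particles in this ball is, on $G_t$, at most $(CNr_1^3)^k$. Since $Nr_1^3=D^3\gg k$, this number exceeds $C'Nr_1^3$ with probability at most $(2C/C')^k$. For large $C'$ we can sum over $\Tt$ and over a net of centres. The net has polynomial size by Lemma \ref{noise}(c).

(iii) Suppose that $r_{jk}(t)<2r_0$, and let $n=\lfloor t/r_0\rfloor$. Then $Y_{jk}(nr_0)$ lies in $\mathcal T^{r_0,n}_{jk}$, together with its $r_0$-neighbourhood. By \eqref{tubevol}, the total probability is at most $CN^2D^{13}r_0^2=CD^{-3}$. The initial bound holds because $f_0$ is bounded.

(iv) Use two roots at the same time. The conditional expectations of $S_{jk}([0,T])$, $S_{jk}(B'_{jk})$ and $S_{jk}(B''_{jk})$ are at most $N^{-2}D^{10}$, $N^{-2-\sigma/2}D^{10}$ and $CN^{-2}\log^2N$, respectively. Apply Markov's inequality and Lemma \ref{noise}(c).

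(v) The points $\bar X^j_s$ are independent with bounded density. The variables $K_{r_1}(x-\bar X^j_s)$ are bounded by $qr_1^{-2}$ and have variance at most $C/r_1$. For fixed $s$ and $x$, Bernstein's inequality bounds the probability of either failure by $C\exp(-cD^3)$. A net of polynomial size suffices, since $\Ee\sup_{s\le T}|\bar Z_s|^\theta<\infty$.
\end{proof}

We next pass from these bounds at fixed times to bounds on impulses.

\begin{proposition}\label{impulse}
It is likely that the following hold for all $t\in\Tt$ for which $G_t$ occurs.
\begin{itemize}
\item[{\rm(i)}] $\sum_{k\notin\Cl(j,t)}J_{jk}(t)\le D^3\Delta$ for all $j$.
\item[{\rm(ii)}] $J_{jk}(t)\le D^{12}$, and $J_{jk}(B)^2\le D^{14}S_{jk}(B)$ for Borel $B\subset[0,t]$. In particular, $\sum_{j\ne k}J_{jk}(t)^2\le D^{25}$.
\item[{\rm(iii)}] All but at most $2D$ particles are calm at time $t$, and $|Z^j_t-z^j_t|\le D/2$ for all $j$.
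\end{itemize}
\end{proposition}

\begin{proof}
We work on the events of Lemmas \ref{noise} and \ref{stats}.

(i) A particle outside $\Cl(j,t)$ has not been in contact with $j$. By (G2) and \eqref{rate}, the square of the sum is at most $TD^4\delta^\beta N^{-\sigma}\Gamma(j,t)\le TD^5\Delta^2$.

(ii) We claim that, for $u\le t$ and $B\subset[0,u]$,
\begin{equation}\label{kinematic}
J_{jk}(B)^2\le(\log N)^5\,I\,S_{jk}(B),\qquad I:=1+I_j(u)+I_k(u).
\end{equation}
We may assume that $r_{jk}\le r_1$ on $B$. Write $V=V^j-V^k$. For dyadic $w\in[N^{-1/3}/2,1]$, let $B_w$ be the part of $B$ where $w\le|V|\wedge1<2w$.

By Lemma \ref{noise}(e) and \eqref{force}, we can split $[0,u]$ into at most $CIw^{-2}\log^2N$ intervals of length at most $cw$, such that on each of them $L^j-L^k$ oscillates by at most $w/10$ and $\int(|F^j|+|F^k|)\le w/10$. Suppose that such an interval contains a point $s_0\in B_w$. Then $|V-V_{s_0}|\le|V_{s_0}|/2$ on the interval, by Gronwall's lemma. So one component of $X^j-X^k$ increases at rate at least $w/2$. Since $r_{jk}\ge r_0$, the interval contributes at most $Cw^{-1}\log N$ to $\int_{B_w}r_{jk}^{-1}$. Thus
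$$
\int_{B_w}r_{jk}^{-1}\,\dd s\le CIw^{-3}\log^3N,\qquad\int_{B_w}r_{jk}^{-3}\,\dd s\le8w^3N^2S_{jk}(B_w).
$$
The Cauchy--Schwarz inequality gives $J_{jk}(B_w)^2\le CI\,S_{jk}(B_w)\log^3N$. By H\"older's inequality, the times with $|V|<N^{-1/3}$ contribute at most $CN^{-1/3}S_{jk}(B)^{2/3}\le S_{jk}(B)^{1/2}$ to $J_{jk}(B)$. Summation over $w$ proves \eqref{kinematic}.

Let $J=\max_{j\ne k}J_{jk}(t)$. By (i) and (G5), $I\le3+2n_0J$. Then \eqref{kinematic} gives $J^2\le(3+2n_0J)D^{11}\log^5N$, and so $J\le D^{12}$. The other assertions follow from \eqref{kinematic} and Lemma \ref{stats}(iv).

(iii) By (ii) and Lemma \ref{stats}(iv), $J_{jk}(B'_{jk}\cap[0,t])\le1$. The set $[0,t]\setminus B'_{jk}$ is an interval starting at $0$. Call the pair \emph{hard} if $J_{jk}([0,t]\setminus B'_{jk})>1$. By (i), the pairs which are not hard contribute at most $2n_0+1$ to any $I_j(t)$. In particular, a particle which belongs to no hard pair is calm.

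For a hard pair, choose $u\notin B'_{jk}$ with $J_{jk}(u)=1$. The impulses change by at most $N^{-10}$ in a grid cell. Applying (i) at the last grid point before $u$, we obtain
$$
\Cl(j,u)=\Cl(k,u)=\{j,k\},\qquad I_j(u)\le2,\qquad I_k(u)\le2 .
$$
Since clusters increase with time, each particle is in at most one hard pair. Also, both particles are calm on $[0,u]$, so \eqref{kinematic} gives $S_{jk}(B''_{jk})\ge(5\log^5N)^{-1}$. By Lemma \ref{stats}(iv), there are at most $D$ hard pairs, and none contains a fast index.

It remains to bound the states of a hard pair. Here we use repulsion. The function
$$
\Psi=\big(1+|Z^j|^2+|Z^k|^2+2q/(Nr_{jk})\big)^{1/2}
$$
has bounded first and second derivatives in the velocities, and $\Psi_0\le C$. The mutual force cancels in It\^o's formula, and all other Coulomb forces have total impulse at most $C$. Hence
$$
\Psi_s\le C+C\int_0^s\Psi_u\,\dd u+\Theta_j+\Theta_k+\mathfrak m^{jk}_s,\qquad s\le t .
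$$
Here $\mathfrak m^{jk}$ is a martingale under $\Pp$, with jumps bounded by $1$ and predictable bracket at most $Cs$. It is likely that $\sup_{s\le T}|\mathfrak m^{jk}_s|\le\log^2N$ for all pairs. Then $\Psi_t\le CD^{1/2}$. Since also $|z^j_t|+|z^k_t|\le CD^{1/2}$, assertion (iii) follows.
\end{proof}

To recover (G4), we must also know that the deflected particles do not gather in a small region. Put $J^*_j(t)=\max_kJ_{jk}(t)$ and $r_2=N^{-1/12}$.

\begin{proposition}\label{spread}
It is likely that, for all $t\in\Tt$ for which $G_t$ occurs, all $x\in\R^3$ and all dyadic $a\in[D^4\Delta,N^{-1/8}]$,
$$
\#\big\{j:\ a\le J^*_j(t)<2a,\ |X^j_t-x|\le r_2\big\}\prec a^{-2}r_2^3 .
$$
\end{proposition}

\begin{proof}
We work on the preceding likely events. After doubling the radius, we may take $x$ in a net of polynomial size. Fix $t,x,a$, and let $n$ be the number to be estimated.

Let $\Phi^j_{s,t}$ be the flow of \eqref{E2} with $\bar E$ and $\Lambda^j$ in place of $E$ and $L$. It is $\Gg$-measurable and has Jacobian $\ee^{-3\gamma(t-s)}$. Gronwall's lemma in the norm $\sqrt{\log N}\,|x|+|v|$ shows that it amplifies perturbations by at most $D$. A counted particle has $I_j(t)\le Ca$. By (G4) and Lemma \ref{noise}(d), it therefore satisfies
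\begin{equation}\label{lands}
\Phi^j_{s,t}(Z^j_s)\in B(x,3r_2)\times B(v^j_t,2D)\qquad\text{for all }s\le t .
\end{equation}
Let $W_{jk,s}$ be the function $\psi(Z^j_s-Z^k_s)$ of the two states, restricted by \eqref{lands} at time $s$ and by $|Z^k_s-z^k_s|\le D$. Then $\int W_{jk,s}^+\le N^{-2}D^7r_2^3$. By Proposition \ref{impulse}(ii), every counted $j$ has a partner $k$ with $J_{jk}(t)\ge a$ and $\int_0^tW_{jk,s}\,\dd s\ge a^2D^{-14}$.

By Proposition \ref{impulse}(i), the graph of pairs with $J_{jk}(t)\ge a$ has degree at most $n_0$. We can thus select $n/(2n_0+2)$ disjoint pairs $(j,k)$ as above. The set $\Cl(j,t)\cup\Cl(k,t)$ of each pair meets at most $2n_0$ other pairs. Hence we can keep a fraction $1/(4n_0+1)$ of the pairs, so that none meets the clusters of another. Give the two members of each retained pair a common time in $[0,t]$. Whatever these times are, the resulting roots are separated.

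Fix an integer $p$. If $n\ge C_p$, we conclude that
$$
\Big(\frac{n\,a^2}{C_pD^{14}}\Big)^p\le\sum_{j_1,k_1,\dots,j_p,k_p\ {\rm distinct}}\int_{[0,t]^p}\I_{G_t}\I_{\{\text{separated}\}}\prod_{l=1}^pW_{j_lk_l,s_l}\,\dd s_1\cdots\dd s_p .
$$
By Proposition \ref{density}, the right-hand side has conditional expectation at most $(D^8r_2^3)^p$. Outside an event of probability $D^{-p}$, we get $n\le C_p(1+D^{23}a^{-2}r_2^3)$. Note that $a^{-2}r_2^3\ge1$. For $p$ large, we can sum over $t$, $x$ and $a$.
\end{proof}

\section{General Result and Proof of Theorem \ref{thm1}}\label{sec6}

\begin{theorem}\label{thm2}
All conclusions of Theorem \ref{thm1} hold under $({\bf H}_0)$ and $({\bf H}_\nu)$.
\end{theorem}

\begin{proof}
Well-posedness is Proposition \ref{limit}. Choose $\sigma$ in Section \ref{sec3} so that, in addition, $2\sigma<\varepsilon$ and $40\sigma<1-1/\alpha$. In Steps 1 and 2 we work on the intersection of all the likely events above.

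\emph{Step 1: the far field.} Let $t\in\Tt$, and suppose that $G_t$ occurs. Put $\omega=\sqrt{\log N}$ and $u_j=\omega|X^j-\bar X^j|+|V^j-\bar V^j|$. On $[0,t]$,
$$
u_j'\le C\omega u_j+\Err+Cr_1+qI_j' .
$$
Define $b$ by $b'=C\omega b+\Err+Cr_1$ and $b(0)=0$. Gronwall's lemma and Proposition \ref{impulse}(i) give
\begin{equation}\label{dev}
\sup_{[0,s]}u_j\le b(s)+D^4\Delta+D^2J^*_j(s),\qquad s\in\Tt\cap[0,t].
\end{equation}
Fix such an $s$ and a point $x$. We estimate
$$
\Sigma:=\frac1N\sum_j\big|K_{r_1}(x-X^j_s)-K_{r_1}(x-\bar X^j_s)\big| .
$$
By Lemma \ref{stats}(ii),(v) and Proposition \ref{impulse}(iii), both configurations have at most $CNr_1^3$ points in each ball of radius $r_1$. This has two consequences. By \eqref{Klip}, the indices with $|X^j_s-\bar X^j_s|\le\lambda$ contribute at most $C\lambda\log N$ to $\Sigma$. Also, any $n$ indices contribute at most $C((n/N)^{1/3}+r_1)$.

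The indices with $|X^j_s-\bar X^j_s|\le2b/\omega+D^8\Delta$ thus contribute at most $C\omega b+D^9\Delta$. For the others, \eqref{dev} gives $|X^j_s-\bar X^j_s|\le2D^2J^*_j$ and $J^*_j\ge2D^4\Delta$. Group them by the dyadic $a$ with $a\le J^*_j<2a$. By Proposition \ref{impulse}(ii), at most $D^{25}a^{-2}$ indices have $J^*_j\ge a$.

The groups with $a>N^{-1/8}$ contain $\prec N^{1/4}$ indices in total, and so contribute $\prec N^{-1/4}$. In a group with $a\le N^{-1/8}$, the displacements are below $r_2/2$. The particles with $|X^j_s-x|>r_2$ then contribute $\prec(aNr_2^3)^{-1}\le N^{-1/2}$, by \eqref{Klip}. By Proposition \ref{spread}, the remaining ones contribute
$$
\prec\min\big\{a,\ (a^{-2}r_2^3/N)^{1/3}\big\}\le a^{2/5}\big(a^{-2}N^{-5/4}\big)^{1/5}=N^{-1/4}.
$$
There are $O(\log N)$ groups. Together with Lemma \ref{stats}(v), this yields
$$
\Err(s)\le C\omega b(s)+D^{C_0}\Delta .
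$$
The inequality extends to all $s\le t$. Indeed, within a grid cell the particles move by at most $N^{-10}$, and $\bar E$ changes by at most $CN\,\Ee[|\bar X_s-\bar X_{s'}|\wedge1]\le N^{-10}$. Gronwall's lemma now gives
\begin{equation}\label{far}
b(s)\prec\Delta,\qquad\Err(s)\prec\Delta\qquad(s\le t).
\end{equation}

\emph{Step 2: the good event persists.} By Lemma \ref{stats}(iii),(v), $G_0$ occurs. Suppose that $G_t$ occurs for some $t\in\Tt$, and let $t'$ be the next grid point. At time $t$, Lemma \ref{stats}, Proposition \ref{impulse} and \eqref{far} give the improved bounds
$$
|Z^j-z^j|\le D/2,\qquad r_{jk}\ge2r_0,\qquad J_{jk}\le D^{12},\qquad\Err\le\Delta N^{\sigma/4}/2,
$$
and every ball of radius $2r_1$ contains at most $CD^3$ particles. As long as (G1) holds, the Coulomb forces are at most $N^3$ and the speeds at most $CN^{2/\theta}$. Since $t'-t\le N^{-20/\theta}$ and $|M^j|\le1$, conditions (G1)--(G4) hold up to $t'$.

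For (G5), note that $(t,t']$ lies in one slot and contains at most one mark. So the exploration from $(j,t')$ reaches at most two contact components, that is, at most $2n_1$ particles, before it arrives at time $t$. Each of them has a cluster of size at most $n_1$ at time $t$. Thus $|\Cl(j,t')|\le2n_1^2=n_0$, and $G_{t'}$ occurs.

By induction, $G_T$ is likely. Assertion (i) follows from (G1), \eqref{dev}, \eqref{far} and Proposition \ref{impulse}(ii), with $\vartheta_j=D^2J^*_j(T)$.

\emph{Step 3: total variation.} Let $P_s$ be the semigroup of $k$ independent copies of $(x+sv+\int_0^sL_u\,\dd u,\ v+L_s)$. For $s\le1$ and $|\varphi|\le1$, the function $P_s\varphi$ is smooth, and
\begin{equation}\label{grad}
|\nabla_vP_s\varphi|\le C_ks^{-1/\alpha},\qquad|\nabla_xP_s\varphi|\le C_ks^{-1-1/\alpha}.
\end{equation}
To see this, split off from $L$ an independent symmetric process $L'$ with L\'evy measure $c_0|z|^{-3-\alpha}\I_{\{|z|\le c_0s^{1/\alpha}\}}\,\dd z$. The law of $(s^{-1-1/\alpha}\int_0^sL'_u\,\dd u,\ s^{-1/\alpha}L'_s)$ does not depend on $s$, and its characteristic function is in the Schwartz class.

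Write ${\bf Z}=(Z^1,\dots,Z^k)$, and define $\bar{\bf Z}$ likewise. By Step 2 and Proposition \ref{density}, we have $\Cl(i,T)=\{i\}$ for all $i\le k$, outside an event of probability $C_kN^{-c}$. In that case $|F^i|\le C+qD^4/(N\delta^2)$ and $J^*_i\le D^3\Delta$. Hence, with probability at least $1-C_kN^{-c}$, on all of $[0,T]$ we have $|{\bf Z}-\bar{\bf Z}|\le N^{-1/4+2\sigma}$, and the velocity drifts of ${\bf Z}$ and $\bar{\bf Z}$ are at most $N^{3\sigma}$.

Let $h=N^{-1/10}<t$, and let $\varphi$ be continuous with $|\varphi|\le1$. On $[t-h,t]$, switch off the velocity drift when it first exceeds $N^{3\sigma}$, and apply It\^o's formula to $P_{t-s}\varphi$ along the resulting process. By \eqref{grad},
$$
|\Ee\varphi({\bf Z}_t)-\Ee P_h\varphi({\bf Z}_{t-h})|\le C_k\big(N^{3\sigma}h^{1-1/\alpha}+N^{-c}\big),
$$
and the same bound holds for $\bar{\bf Z}$. Again by \eqref{grad},
$$
|\Ee P_h\varphi({\bf Z}_{t-h})-\Ee P_h\varphi(\bar{\bf Z}_{t-h})|\le C_k\big(h^{-2}N^{-1/4+2\sigma}+N^{-c}\big).
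$$
All powers of $N$ on the right-hand sides are negative, by the choice of $\sigma$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem $\ref{thm1}$]
A rotationally invariant $\alpha$-stable process with $\alpha\in(1,2)$ satisfies $({\bf H}_\nu)$ with $\theta=1$. So Theorem \ref{thm2} applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{APST} K. Aoki, M. Pulvirenti, S. Simonella and T. Tsuji, Backward clusters, hierarchy and Wild sums for a hard sphere system in a low-density regime, \emph{Math. Models Methods Appl. Sci.} \textbf{25} (2015).

\bibitem{BFW} J. Bao, R. Fang and J. Wang, Exponential ergodicity of L\'evy driven Langevin dynamics with singular potentials, arXiv:2302.00296.

\bibitem{BDJ} D. Bresch, M. Duerinckx and P.-E. Jabin, A duality method for mean-field limits with singular interactions, arXiv:2402.04695.

\bibitem{BJS} D. Bresch, P.-E. Jabin and J. Soler, A new approach to the mean-field limit of Vlasov--Fokker--Planck equations, arXiv:2203.15747.

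\bibitem{DJ} M. Duerinckx and P.-E. Jabin, A duality method for mean-field limits with singular interactions: the 2D Vlasov--Poisson equation and fluctuations, arXiv:2608.04104.

\bibitem{FW} X. Feng and Z. Wang, Modulated Gibbs measure and mean-field limit for 3D Vlasov--Poisson--Fokker--Planck equations, arXiv:2609.08640.

\bibitem{GW} A. Guillin and F.-Y. Wang, Degenerate Fokker--Planck equations: Bismut formula, gradient estimate and Harnack inequality, \emph{J. Differential Equations} \textbf{253} (2012).

\bibitem{HJMRZ} Z. Hao, J.-F. Jabir, S. Menozzi, M. R\"ockner and X. Zhang, Propagation of chaos for moderately interacting particle systems related to singular kinetic McKean--Vlasov SDEs, arXiv:2405.09195.

\bibitem{HJ} M. Hauray and P.-E. Jabin, Particle approximation of Vlasov equations with singular forces: propagation of chaos, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} \textbf{48} (2015).

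\bibitem{HM} D. P. Herzog and J. C. Mattingly, Ergodicity and Lyapunov functions for Langevin dynamics with singular potentials, \emph{Comm. Pure Appl. Math.} \textbf{72} (2019).

\bibitem{HLP} H. Huang, J.-G. Liu and P. Pickl, On the mean-field limit for the Vlasov--Poisson--Fokker--Planck system, arXiv:1804.07002.

\bibitem{JTT} J.-F. Jabir, D. Talay and M. Toma\v{s}evi\'c, Mean-field limit of a particle approximation of the one-dimensional parabolic-parabolic Keller--Segel model without smoothing, arXiv:1712.07490.

\bibitem{JW} N. Jiang and J. Wu, Quantitative propagation of chaos for the repulsive Vlasov--Riesz--Fokker--Planck equation with rough initial data, arXiv:2610.40422.

\bibitem{La} O. E. Lanford III, Time evolution of large classical systems, Lecture Notes in Physics \textbf{38}, Springer, 1975.

\bibitem{LP} D. Lazarovici and P. Pickl, A mean field limit for the Vlasov--Poisson system, \emph{Arch. Ration. Mech. Anal.} \textbf{225} (2017).

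\bibitem{LiP} P.-L. Lions and B. Perthame, Propagation of moments and regularity for the 3-dimensional Vlasov--Poisson system, \emph{Invent. Math.} \textbf{105} (1991).

\bibitem{Lo} G. Loeper, Uniqueness of the solution to the Vlasov--Poisson system with bounded density, \emph{J. Math. Pures Appl.} \textbf{86} (2006).

\bibitem{LM} Y. Lu and J. C. Mattingly, Geometric ergodicity of Langevin dynamics with Coulomb interactions, \emph{Nonlinearity} \textbf{33} (2020).

\bibitem{NN} P. T. Nam and T. T. Nguyen, Propagation of chaos with singular potentials: a weighted duality approach, arXiv:2611.25687.

\bibitem{Sz} A.-S. Sznitman, Topics in propagation of chaos, Lecture Notes in Mathematics \textbf{1464}, Springer, 1991.

\bibitem{Zh} X. Zhang, Derivative formulas and gradient estimates for SDEs driven by $\alpha$-stable processes, \emph{Stochastic Process. Appl.} \textbf{123} (2013).

\end{thebibliography}

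\end{document}
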